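\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Ql}{{\mathbb Q}_\ell}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\pD}{{}^pD}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Fr}{\mathrm{Fr}}
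\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[Sections of cubic threefold fibrations]{Spaces of sections of cubic
threefold fibrations and Manin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre conjecture, with equidistribution and a power
saving, for smooth cubic threefolds over global function fields that contain
no line over any constant field extension. The characteristic must exceed
three, and the size of the constant field must exceed an absolute constant.
The base curve, the height of the equation, and the singular fibers are
arbitrary. The proof determines the cohomology of spaces of sections in a
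range of degrees proportional to the height.
\end{abstract}

\maketitle

\section{Introduction}

Let $k=\bF_q$ have characteristic $p>3$, let $B$ be a smooth projective
geometrically connected curve of genus $g$ over $k$, and put $F=k(B)$.
A {\em cubic threefold fibration} $\pi:\cX\ra B$ is a flat family, with smooth
generic fiber $X$, cut out by a form
$$f\in\Gamma(\Sym^3\cE^\vee\otimes I)$$
in the bundle of lines $\bP(\cE)$. Here $\cE$ has rank five and $I$ is
invertible. A section $s$ of degree $d=\deg s^*\cO(1)$ has anticanonical
height $h=2d+\deg\cE-\deg I$. Manin's conjecture \cite{FMT}, in Peyre's
refined form \cite{Pe}, predicts that the number of such sections, outside a
thin set, is asymptotic to $q^h$ times a Tamagawa number.

Hassett and Tschinkel \cite{HT} approach the existence, approximation, and
distribution of rational points through the geometry of spaces of sections.
For quadric surfaces they show that these spaces are open in projective
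bundles over a Jacobian, and they name cubic threefolds as a case where the
geometry is far more complicated. A smooth cubic threefold is irrational, and
we have no parametrization of its sections. We show that they can be counted
nevertheless.

Throughout, we assume:
\begin{equation}\tag{L}\label{L}
\text{$X$ contains no line defined over $\bar k(B)$.}
\end{equation}
This follows from an open condition at a single place
(Remark~\ref{rema:lines}). A line over $F$ would carry about $q^h$ points by
itself. Our main result, Theorem~\ref{theo:main}, gives an absolute constant
$q_0$ such that, for $q\ge q_0$,
$$\#\{x\in X(F):\deg x=d\}=\frac{q^{4(1-g)}\,\#\Pic^0(B)(k)}{q-1}
\prod_v\big((1-q_v^{-1})\,\tau_v(X(F_v))\big)\cdot q^{h}
+O(q^{h-d/10^5}).$$
Here $\tau_v$ is the local Tamagawa measure. No points are removed, and the
same formula holds with congruence conditions at any finite set of places.
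In particular $X$ satisfies the Hasse principle and weak approximation. As
$q_0$ is absolute, this applies to all cubics satisfying \eqref{L} over one
fixed global field.

The published results on smooth cubic forms stop well short of five
variables. Over $\bF_q(t)$, Browning and Vishe \cite{BV} treat eight
variables, and Glas and Hochfilzer \cite{GH} treat diagonal forms in seven.
Browning, Glas, and Wang \cite{BGW} reach sums of six cubes, assuming a ratios
conjecture. Tian \cite{Ti} proves the Hasse principle in six variables for
$p>5$. Counting by homological stability was proposed by Batyrev and by
Ellenberg and Venkatesh \cite{EV}. It was carried out for split quartic del
Pezzo surfaces by Das, Lehmann, Tanimoto, and Tosteson \cite{DLTT}, and for
certain quartic del Pezzo fibrations by Tanimoto \cite{Ta}. These last
arguments rely on birational morphisms to quadrics.

Our method is to allow base points, and then to remove them. Sections with
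base points form a cone, and imposing one more base point cuts out the cone
of the next lower degree. A contraction argument then gives stability of
cohomology. The stable value is purely local, much as in Gaitsgory's
contractibility theorem for rational maps \cite{Ga}. We remove the base
points by inclusion--exclusion. Since $X$ has Fano index two, dimension
estimates just fail to control the tail of this process. The missing saving
comes from the monodromy of the six lines through a section.

\

The paper is arranged as follows. Section~\ref{sect:free} bounds the
dimension of the locus of sections with unbalanced normal bundle, and
Section~\ref{sect:lines} does the same for sections with small monodromy.
Section~\ref{sect:local} describes the singularities caused by base points.
Stability is proved in Section~\ref{sect:stable}, and base points are removed
in Section~\ref{sect:sieve}. Section~\ref{sect:AA} contains the counting
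theorem and its consequences.

\section{Cubic forms, normal bundles, and heights}
\label{sect:free}

Until Section~\ref{sect:AA} we work over $\bar k$, and write $K=\bar k(B)$.
Fix a non-empty finite set $\Sigma\subset B$ such that $\pi$ is smooth over
$B^\circ=B\setminus\Sigma$. Fix an open subset $\cX^\circ$ of the smooth locus
of $\pi$ that contains $\pi^{-1}(B^\circ)$. Implied constants depend only on
these data, and $d$ is large with respect to them. The symmetric trilinear
form attached to $f$ is written $f(x,y,z)$.

A section $s$ of degree $d$ is a line subbundle $\lambda\subset\cE$ of degree
$-d$ on which $f$ vanishes. Since $X$ is smooth, the gradient
$\cE\ra\lambda^{-2}\otimes I$ vanishes only over $\Sigma$, and to bounded
order. Let $T_s$ be its kernel. The bundle
$$N_s=\Hom(\lambda,T_s/\lambda)$$
has rank three and degree $2d+O(1)$, and $\Gamma(N_s)$ is the tangent space to
the space of sections. If $s$ lies in $\cX^\circ$ then $N_s$ is its normal
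bundle, of degree $h$.

Set $\eta=1/200$. We call $s$ {\em $\eta$-free} if each quotient line bundle
of $N_s$ has degree at least $\eta d$. Serre duality then gives
\begin{equation}\label{eqn:free}
H^1(N_s(-A))=0\quad\text{ whenever }\deg A<\eta d-2g+2.
\end{equation}
We often use the following consequence of Riemann--Roch, valid over any
extension of $\bar k$. A bundle of slope $\mu$ has a line subbundle of degree
at least $\mu-O(1)$, and a quotient line bundle of degree at most $\mu+O(1)$.

\begin{prop}\label{prop:dim}
The sections of $\cX$ of degree $d$ that are not $\eta$-free form a set of
dimension at most $(2-\eta)d+O(1)$. Consequently, the space of all sections of
degree $d$ has dimension at most $2d+O(1)$.
\end{prop}

Over the complex numbers, bounds of this type are due to Lehmann, Riedl, and
Tanimoto \cite{LRT}. Step 2 below follows Heath-Brown's idea of covering a
cubic surface by planes of small height \cite{HB}.

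\begin{proof}
Suppose that $Z$ is an irreducible variety of such sections with
$\dim Z\ge(2-\eta)d$. Put $k'=\bar k(Z)$ and $K'=k'(B)$, and let $s$ be the
generic member, defined over $k'$.

{\em Step 1: $\lambda$ lies in a subbundle $W\subset\cE$ of rank four with
$\deg\cE/W\le3\eta d+O(1)$.} It suffices to find any proper subbundle
containing $\lambda$ of degree at least $-3\eta d-O(1)$, since Riemann--Roch
lets us enlarge it.

Let $N_s\ra Q$ be a quotient line bundle of least degree $a$, with kernel
$N'$. The non-vanishing of $\Hom(N_s,\cO(A))$ is insensitive to field
extension, so $a\le\eta d+O(1)$. Write $N'=\Hom(\lambda,\Pi/\lambda)$, where
$\Pi\subset T_s$ has rank three and degree $-d-a+O(1)$. Let $N'\ra Q'$ be a
quotient line bundle of least degree $a'$. Its kernel corresponds to a
rank-two subbundle of $\cE$ of degree $-a-a'+O(1)$. We may therefore assume
that $a'-2\eta d$ exceeds any given constant.

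The derivations of $k'/\bar k$ form a space of dimension $\dim Z$, embedded in
$\Gamma(N_s)$ by differentiating $\lambda$. Those landing in $\Gamma(N')$ have
codimension at most $h^0(Q)\le\eta d+O(1)$. On differentiating $\Pi$ as well,
they give sections of
$$N'\oplus\Hom(\Pi/\lambda,\cE/\Pi).$$
Let $\cD$ be the subsheaf they generate. Being globally generated, it
satisfies
$$\deg\cD\ge h^0(\cD)-\operatorname{rank}\cD\ge(2-2\eta)d-O(1).$$
Each element of its generic fiber comes from a derivation $\partial$ of
$K'/K$.

If $\partial$ preserves $\lambda$ then it preserves $T_s$. So the kernel of
$\cD\ra N'$ lies in $\Hom(\Pi/\lambda,T_s/\Pi)=\Hom(N',Q)$. A non-zero
subsheaf of this bundle has degree at most $a-a'+O(1)$, and every subsheaf of
$N'$ has degree at most $\deg N'$. A non-zero kernel would thus force
$\deg\cD\le2d-a'+O(1)$, which is impossible. Hence $\cD$ embeds in $N'$.

Let $A=\cD$ if $\cD$ has rank one, and $A=\ker(\cD\ra Q')$ otherwise. Then
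$\deg A+a'\ge\deg\cD$. Consider the map
$$A\otimes\Pi/\lambda\ra\cE/\Pi.$$
Each quotient line bundle of the source has degree at least
$\deg A+a'-d\ge(1-2\eta)d-O(1)$. If the map is non-zero, its image contains a
line subsheaf of degree at least $(1-2\eta)d-O(1)$. The saturated preimage of
that subsheaf in $\cE$ has degree at least $-3\eta d-O(1)$, as required.

Suppose the map is zero, and let $x$ span $\lambda$ over $K'$. There is then a
derivation with $\partial\Pi\subset\Pi$ and $y:=\partial x\notin K'x$.
Differentiating $f(x,x,\Pi)=0$ gives $f(x,y,\Pi)=0$. Differentiating
$f(x,y,y)=0$ gives $f(y)=0$. So $x$ and $y$ span a line on $X_{K'}$.
Specializing to a general point of $Z$ contradicts \eqref{L}.

{\em Step 2: counting parameters.} We return to $\bar k$. The subbundles $W$
with $\deg\cE/W=w$ depend on at most $5w+O(1)$ parameters. The bundle
$W/\lambda$ has a quotient line bundle of degree $y\le d/3+O(1)$. Let
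$\Pi'\subset W$ be the corresponding subbundle of rank three, and set
$y_+=\max(y,0)$. A bounded twist of $W^\vee$ is globally generated, so for
fixed $W$ the choice of $\Pi'$ depends on at most $w+4y_++O(1)$ parameters.
Subbundles of $\cE$ have degree bounded above, so
$h':=-\deg\Pi'\ge y_+-O(1)$.

Consider the plane cubic $X\cap\bP(\Pi')$ over $K$. If it is not geometrically
integral then, by \eqref{L}, it consists of three conjugate lines and has at
most one $K$-point. Otherwise let $S\ra B$ be a resolution of its closure,
with hyperplane class $H$. As $X$ contains no plane, $f|_{\Pi'}$ vanishes on
fibers to bounded total order. Hence $H^2=3h'+O(1)$. A section $s$ of $S$ of
degree $d$ satisfies $(H-3s)^2\le0$ by the Hodge index theorem, that is,
$$s^2\le(2d-h')/3+O(1).$$
Such sections therefore depend on at most $(2d-y_+)/3+O(1)$ parameters. Adding
up,
$$\dim Z\le6w+\tfrac{11}3y_++\tfrac23d+O(1)
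\le\big(\tfrac{17}9+18\eta\big)d+O(1).$$
This is less than $(2-\eta)d$, a contradiction. The last assertion follows
from \eqref{eqn:free}.
\end{proof}

\section{Lines through a section}
\label{sect:lines}

The lines through a point $x$ of a smooth cubic threefold are cut out by the
conic $f(x,y,y)=0$ and the cubic $f(y)=0$ in the plane of tangent directions.
Let $\cX^{\reg}\subset\pi^{-1}(B^\circ)$ be the open set where the conic is
smooth and there are six distinct lines. These lines form a finite \'etale
cover of $\cX^{\reg}$. Fix a prime $\ell\neq p$. Let $\cS$ be the permutation
local system of this cover, and put $\cS_0=\cS/\Ql$.

We use two facts from \cite{AK}. The variety $F_1(X)$ of lines on $X$ is a
smooth geometrically irreducible surface. Its tangent bundle is isomorphic to
the tautological subbundle of rank two.

\begin{lemm}
The set $\cX^{\reg}$ is non-empty.
\end{lemm}
\begin{proof}
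The universal line is integral and has degree six over $X$. As $p>3$, it is
generically \'etale over $X$.

Suppose the conic is singular at the generic point $x$, and let $y$ represent
a singular point. After subtracting a multiple of $x$ from $y$, we have
$f(x,y,\cdot)=0$. Differentiating $f(x,y,y)=0$ in a tangent direction $v$
gives $f(v,y,y)=0$. So $f(y,y,\cdot)=cf(x,x,\cdot)$ for some $c$. Then $X$ is
singular at $\sqrt{-c}\,x+y$, a contradiction.
\end{proof}

We call a section $s$ of $\cX^\circ$ {\em general} if it is $\eta$-free, it
meets $\cX^{\reg}$, and the Galois group of $K$ permutes the six lines through
$s$ transitively. The last condition says that $s^*\cS_0$ has no non-zero
invariants.

\begin{prop}\label{prop:general}
The sections of $\cX^\circ$ of degree $d$ that are not general form a set of
dimension at most $(2-\eta)d+O(1)$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:dim} we need only consider $\eta$-free sections. On
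these, evaluation at $\eta d-O(1)$ general points of $B$ is smooth by
\eqref{eqn:free}. This gives the bound for sections missing $\cX^{\reg}$.

A Galois-stable pair of lines through $s$ spans a plane whose residual line is
defined over $K$. So \eqref{L} excludes orbits of size one or two. It remains
to treat an irreducible family $Z$ of sections with an orbit of size three.
Define $k'$ and $K'$ as before. After an \'etale base change of $Z$, we have a
point $l\in F_1(X)(K'')$ over a cubic extension $K''/K'$, whose conjugates
$l_1,l_2,l_3$ pass through the generic section $s$.

A tangent vector $v$ to $X$ at $s$ moves each $l_i$. This gives a vector
$\theta_i(v)$ in the tangent space to $F_1(X)$ at $l_i$, which we identify
with the two-dimensional vector space underlying $l_i$. Each $\theta_i$ is
surjective. The directions of the $l_i$ are independent, since they are three
points of a smooth conic. Hence the $K'$-linear map
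$$\theta=\theta_1+\theta_2+\theta_3:N_s\otimes K'\ra\cE\otimes K'$$
is non-zero.

Let $\partial$ be a derivation of $k'/\bar k$, viewed in $\Gamma(N_s)$. The
coordinates of $\theta(\partial)$ are
$\langle\operatorname{Tr}_{K''/K'}l^*\omega_j,\partial\rangle$, for five fixed
regular one-forms $\omega_j$ on $F_1(X)$. These extend to relative forms on a
projective model of $F_1(X)$ over $B$, with poles bounded by a fixed divisor
on $B$. The model is proper and the trace of a regular form is regular, so the
poles of $\theta(\partial)$ are bounded by that same divisor. Thus a subspace
of derivations of codimension $O(1)$ consists of sections of a proper
subbundle of $N_s$. By \eqref{eqn:free}, such sections have codimension at
least $\eta d-O(1)$ in $\Gamma(N_s)$, which has dimension $2d+O(1)$.
\end{proof}

\section{Quasi-sections and their local models}
\label{sect:local}

Choose a Poincar\'e bundle $\cL$ on $B\times\Pic^d(B)$, and set
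$$V_d=\{(L,x):L\in\Pic^d(B),\ x\in\Gamma(L\otimes\cE),\ f(x)=0\}.$$
This is a cone over $\Pic^d(B)$. It is locally cut out by
$\chi(L^3\otimes I)$ equations in a vector bundle, and has expected dimension
$$n=h+4-3g.$$
A non-zero $x$ factors as $x=us$, where $u$ defines the {\em base divisor}
$D$, of degree $\mu$, and $s$ is a section of degree $d-\mu$.

Set $\delta=\eta/10$. We call $x$ {\em good} if $\mu\le\delta d$ and $s$ is
$\eta$-free. By Proposition~\ref{prop:dim}, the locus with given $\mu$ has
dimension at most $n-\mu+O(1)$. The locus where $s$ is not $\eta$-free has
dimension at most $n-\eta d+O(1)$. In particular,
\begin{equation}\label{eqn:bad}
\dim\{x\text{ not good}\}\le n-\delta d+O(1).
\end{equation}

\subsection*{General facts on \'etale sheaves}
The coefficients $\Lambda$ are $\bF_\ell$ or $\Ql$, and all functors are
derived. We use the following facts; see \cite[2.2, 4.1.10]{BBD} and
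\cite[6.1]{Ve}.
\begin{itemize}
\item[(a)] Direct image under an open immersion preserves $\pD^{\ge a}$, and
so does $\psi^!$ for $\psi$ quasi-finite. Restriction to a subscheme locally
defined by $r$ equations takes $\pD^{\ge a}$ to $\pD^{\ge a-r}$. In particular
$\Lambda_{V_d}\in\pD^{\ge n}$.
\item[(b)] An object of $\pD^{\ge a}$ with support of dimension at most $e$
has no cohomology in degrees less than $a-e$. Hence deleting a closed set of
dimension at most $e$ does not change the cohomology of an object of
$\pD^{\ge a}$ in degrees less than $a-e-1$.
\item[(c)] A $\bG_m$-equivariant constructible complex on a cone has the same
cohomology as its restriction to the zero section.
\end{itemize}

\subsection*{The basic construction}
We use a variant of Drinfeld's model \cite{Dr} for the theorem of Grinberg and
Kazhdan \cite{GK}. The comparison of such models with spaces of maps from a
curve appears in \cite{BNS}.

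Let $b\in B$, with uniformizer $t$. Trivialize $\cE$ and $I$ on an affine
neighborhood of $b$. Given an index $i$ and integers $e\ge0$ and $\nu\ge1$,
let $Y_b$ be the affine scheme parametrizing
\begin{itemize}
\item an effective divisor $G$ of degree $e$ in this neighborhood;
\item $\xi_i\in\cO_{\nu b+G}$, and $\xi_j\in\cO_{\nu b+2G}$ for $j\ne i$;
\end{itemize}
such that $\partial_if(\xi)$ generates the ideal of $G$ in $\cO_{\nu b+G}$,
and $f(\xi)=0$ in $\cO_{\nu b+2G}$. The first condition makes the second
independent of the lift of $\xi_i$.

Suppose $(i_b,e_b,\nu_b)$ is given for each $b$ in a finite set $S$. Let $V^S$
parametrize points of $V_d$ together with divisors $G_b$ and trivializations
of $L$ on $A_b=\nu_bb+2G_b$. We require that the $A_b$ be disjoint, and that
$\partial_{i_b}f(x)$ define $G_b$ near $A_b$. There are morphisms
$$V_d\longleftarrow V^S\longrightarrow Y_S:=\prod_{b\in S}Y_b,$$
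and the first is smooth.

Given $x\neq0$, we always choose $i_b$ so that
$e_b=\ord_b\,\partial_{i_b}f(x)$ is minimal, and lift $x$ to $V^S$ with
$G_b=e_bb$. Then $e_b$ is twice the multiplicity of $b$ in $D$, up to a
bounded error that vanishes for $b\notin\Sigma$.

\begin{prop}\label{prop:smooth}
Let $x=us$. Assume that $S$ contains $\Sigma$ and the base points of $x$, and
that $H^1(N_s(-A))=0$, where $A=\sum_{b\in S}A_b$. Then $V^S\ra Y_S$ is smooth
at the lifts of $x$.

For $E\subset S$, pullback along $V^E\ra Y_E$ therefore commutes, near these
lifts, with $\iota_*$ and $\iota^!$ for every immersion $\iota$ into $Y_E$.
\end{prop}
\begin{proof}
Let $\cE'\subset L\otimes\cE$ consist of the vectors whose coordinate $i_b$
vanishes on $\nu_bb+G_b$ and whose other coordinates vanish on $A_b$. The
gradient of $f$ at $x$ maps $\cE'$ onto $L^3\otimes I(-A)$. Let $\cN$ be the
kernel.

Take a small extension of Artin rings, a deformation of our point over the
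smaller ring, and a lift of its image in $Y_S$. Lift $L$ and its
trivialization arbitrarily. Locally on $B$, lift $x$ compatibly with the
prescribed $\xi$. The error $f(x)$ lies in $L^3\otimes I(-A)$, so it can be
corrected by a local section of $\cE'$. The corrected lifts form an
$\cN$-torsor, which gives an obstruction in $H^1(\cN)$.

Changing the lift of $L$ and its trivialization changes the obstruction by an
arbitrary element in the image of $x:H^1(\cO(-A))\ra H^1(\cN)$. This map is
onto, because $\cN/\cO(-A)x$ contains $N_s(D-A)$ with torsion cokernel. This
proves smoothness.

The map $V^S\ra V^E$ is smooth, and $Y_S\ra Y_E$ is a product projection. The
last assertion follows from smooth base change and the K\"unneth formula
\cite{De1}.
\end{proof}

By \eqref{eqn:free}, the hypothesis holds if $x$ is good, all $\nu_b=1$, and
$\#S\le2\delta d+O(1)$. Indeed, $\deg A\le6\delta d+O(1)$ in that case.

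\subsection*{Approximation by jets}
Fix a finite set $E\supset\Sigma$, and take $\Lambda=\bF_\ell$. Let $J_\nu$ be
the scheme of solutions of $f=0$ on the divisor $\nu E$. Let
$\iota_\nu:J_\nu^\circ\ra J_\nu$ be the open subset where the value at each
$b\in E$ is non-zero and represents a point of $\cX^\circ$. Put
$$\cF_\nu=\iota_{\nu*}\Lambda.$$
We use the same symbol for its pullback to any scheme over $J_\nu$. There are
natural maps $\cF_\nu\ra\cF_{\nu'}$ for $\nu'\ge\nu$.

Fix $e_0$. Consider the jets outside $J_\nu^\circ$ at which all $e_b\le e_0$.
They fall into finitely many locally closed strata $\Delta$, according to the
values of the $e_b$ and of the first indices $i_b$ attaining them. These
conditions involve only jets of order $e_0+1$. We write $i_\Delta$ for the
inclusion of the corresponding locus in any scheme over $J_{e_0+1}$.

\begin{prop}\label{prop:arcs}
Given $\nu>e_0$ and $j$, the map
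$$\cH^j(i_\Delta^!\cF_\nu)\ra\cH^j(i_\Delta^!\cF_{\nu'})$$
vanishes on the model $Y_E$ with parameters $(i_b,e_b,\nu')$, for all large
$\nu'$.
\end{prop}
\begin{proof}
To lighten notation, take $E=\{b\}$; the general case is identical. Let
$\Spec\,R$ be the open subset of the arc scheme $J_\infty$ where the
coefficient of $t^e$ in $\partial_if$ is invertible. Let $\mathfrak a\subset R$
be generated by the $e$ lower coefficients.

Over a ring in which $\mathfrak a$ is nilpotent, Weierstrass preparation
writes $\partial_if(x)$ uniquely as a unit times a monic polynomial $G$
congruent to $t^e$. Send $x$ to $(G,\xi)$, together with the quotients of the
$x_j$, $j\ne i$, on division by $t^{\nu'}G^2$. The remaining coordinate is
recovered uniquely. Indeed, after substituting $x_i=\xi_i+t^{\nu'}Gz$ and
dividing by $t^{\nu'}G^2$, the equation $f=0$ reads
$$c_0+c_1z+t^{\nu'}(\cdots)=0,$$
with $c_1$ a unit, and Hensel's lemma applies. So the completion of
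$\Spec\,R$ along $\mathfrak a$ is isomorphic, over $J_{\nu'}$, to that of
$Y_b\times\bA^\infty$ along $\{G=eb\}$.

We now use the Fujiwara--Gabber theorem, in the form proved in
\cite[\S6]{BM}. It says that if a ring, not necessarily noetherian, is
henselian along a finitely generated ideal $\mathfrak a$, then passing to its
completion preserves the cohomology of any torsion sheaf on the complement of
$V(\mathfrak a)$. Thus local cohomology along $V(\mathfrak a)$ can be computed
on the completion. It follows that $i_\Delta^!\cF_\nu$ and
$i_\Delta^!\cF_{\nu'}$ on $J_\infty$ are the pullbacks of the corresponding
complexes on $Y_b$, along a projection with fiber $\bA^\infty$. In particular
they are constructible, and it suffices to prove the vanishing on $J_\infty$.

On $J_\infty$ we have $\varinjlim\cF_{\nu'}=\iota_{\infty*}\Lambda$. This is
killed by $i_\Delta^!$, since $\Delta$ is disjoint from $J^\circ_\infty$. So
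$\varinjlim\cH^j(i_\Delta^!\cF_{\nu'})=0$. A constructible sheaf that dies in
this colimit dies at a finite stage.
\end{proof}

\section{Stability and cohomology}
\label{sect:stable}

For a finite set $E\supset\Sigma$, let $\Omega_E\ra\Pic^d(B)$ parametrize
tuples of non-zero vectors in $(L\otimes\cE)_b$, $b\in E$, that represent
points of $\cX^\circ$. This is a smooth variety. Let $U_E\subset V_d$ be the
open set of those $x$ whose values on $E$ lie in $\Omega_E$. Base points are
allowed outside $E$.

\begin{prop}\label{prop:stable}
Suppose that $\#(E\setminus\Sigma)\le\delta d$. Then evaluation induces
isomorphisms
$$H^j(\Omega_E,\Lambda)\simeq H^j(U_E,\Lambda),\qquad j\le\delta d-O(1).$$
The implied constant is independent of $E$.
\end{prop}
\begin{proof}
The case $\Lambda=\Ql$ follows from the case $\Lambda=\bF_\ell$.

{\em Step 1: raising the degree.} Choose $c\notin E$, and form $V_{d+1}$ using
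$\cL(c)$. Then $V_d\subset V_{d+1}$ is the subcone $\{x(c)=0\}$, locally
defined by five equations, and $\Omega_E$ is unchanged. Let $\cG_d$ be the
direct image of $\Lambda$ under $U_E\subset V_d$. Applying (c) twice,
$$R\Gamma(V_{d+1},\cG_{d+1})=R\Gamma(V_d,\cG_{d+1}|V_d).$$

We claim that the base change map $\cG_{d+1}|V_d\ra\cG_d$ is an isomorphism at
each good $x\in V_d$. Apply Proposition~\ref{prop:smooth} to both $V_d$ and
$V_{d+1}$, with $S$ the union of $E$, $c$, and the base points of $x$. The two
maps to $Y_E$ are compatible. Both complexes are therefore pulled back from
the same direct image on $Y_E$, which proves the claim.

The cone of the base change map lies in $\pD^{\ge n-O(1)}$ by (a). By
\eqref{eqn:bad} and (b), it has no cohomology in degrees up to
$\delta d-O(1)$. So in this range $H^j(U_E)$ is unchanged when $d$ increases.
It remains to prove the assertion for fixed $E$ and $j$, and $d$ as large as
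we please.

{\em Step 2: the stable value.} The schemes $J_\nu$ and $J_\nu^\circ$ are
invariant under multiplication by units, so we may twist them by $\cL$. Then
$J_\nu$ becomes a cone over $\Pic^d(B)$, receiving an equivariant map from
$V_d$. Also $J_\nu^\circ\ra\Omega_E$ is a tower of affine bundles. By (c),
\begin{equation}\label{eqn:contract}
R\Gamma(V_d,\cF_\nu)=R\Gamma(J_\nu,\cF_\nu)=R\Gamma(\Omega_E,\Lambda).
\end{equation}

Assume $d$ is large in terms of $\nu$. The scheme of pairs $(L,x)$ with
$f(x)=0$ on $\nu E$ is then smooth over $J_\nu$. The preimage of $J_\nu^\circ$
in it is smooth of dimension $g+\chi(L\otimes\cE)-\nu\#E$. Locally, $V_d$ is
cut out in it by $\chi(L^3\otimes I)-\nu\#E$ equations. By (a), we get
$\cF_\nu\in\pD^{\ge n}(V_d)$.

Choose $\mu_0$ large in terms of $j$. Let $V'\subset V_d$ be the complement of
the closure of the locus where $x=0$, or $\mu>\mu_0$, or $s$ is not
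$\eta$-free. We have deleted a set of dimension at most $n-j-3$. Put
$Z=V'\setminus U_E$. By (b) and \eqref{eqn:contract} there is an exact
sequence
$$H^j_Z(V',\cF_\nu)\ra H^j(\Omega_E)\ra H^j(U_E)\ra H^{j+1}_Z(V',\cF_\nu).$$
It is compatible with increasing $\nu$, and the transition maps on the two
middle terms are identities.

On $V'$ the $e_b$ are bounded by some $e_0=2\mu_0+O(1)$. So the outer terms
are filtered by subquotients of the groups
$H^a(\Delta,\cH^{a'}(i_\Delta^!\cF_\nu))$ with $a+a'\le j+1$. The number of
steps is independent of $d$ and $\nu$. For $d$ large,
Proposition~\ref{prop:smooth} transfers Proposition~\ref{prop:arcs} to $V'$.
Applying this once for each step, we find $\nu'$, independent of $d$, for
which the transition maps on both outer terms vanish. Hence the middle map is
bijective.
\end{proof}

\section{Removing base points}
\label{sect:sieve}

Write $\Omega=\Omega_\Sigma$. Let $U\subset U_\Sigma$ be the open set where
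$\mu\le\delta d$, and let $j:M\ra U$ be the open set where $\mu=0$. Then $M$
is a $\bG_m$-torsor over the space $\Sect(\cX^\circ/B,d)$ of sections of
$\cX^\circ$ of degree $d$.

Let $\Conf_m$ denote the ordered configuration space of $m$ points, and put
$$Z_m=\{(x,b_1,\ldots,b_m)\in U\times\Conf_m(B^\circ):x(b_i)=0\text{ for all }i\},
\qquad\pi_m:Z_m\ra U.$$
The alternating \v Cech complex of the finite map $\pi_1$ is an exact sequence
\begin{equation}\label{eqn:cech}
0\ra j_!\Ql\ra\Ql\ra\pi_{1!}\Ql\ra(\pi_{2!}\Ql)^{\sgn}\ra\cdots.
\end{equation}
Applying $R\Hom(-,\Ql)$ gives a finite filtration of $R\Gamma(M,\Ql)$ with
graded pieces
$$R_m=R\Gamma(Z_m,\pi_m^!\Ql)^{\sgn}[m],\qquad0\le m\le\delta d.$$
The generic codimension of $Z_m$ is $m$, which only cancels the shift. We need
a further gain proportional to $m$.

\subsection*{Many base points}
A base point $b$ of $x=us$ is {\em regular} if it is simple and
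$s(b)\in\cX^{\reg}$.

\begin{lemm}\label{lemm:six}
Near the points of $Z_r$ where $x$ is good and $b_1,\ldots,b_r$ are regular,
$\pi_r^!\Ql$ is a tensor product of $r$ complexes. The $i$th has just two
non-zero cohomology sheaves. They are the pullbacks, under
$(x,b_1,\ldots,b_r)\mapsto s(b_i)$, of $\cS_0$ in degree one and $\cS(-1)$ in
degree two.
\end{lemm}
\begin{proof}
Take $r=1$, and work \'etale locally at $x$. Some coordinate of $x$ has a
simple zero at $b_1$. Let $\beta$ be this zero as $x$ varies. Write
$x=z+(t-\beta)w(t)$, where $z=x(\beta)$ lies in a coordinate hyperplane
$\bA^4$. Then $Z_1=\{z=0\}$. The first three coefficients of $f(x)$ in powers
of $t-\beta$ are
$$f_0=f(z),\quad f_1=3f(z,z,w(\beta))+O(z^3),\quad
f_2=3f(z,w(\beta),w(\beta))+O(z^2).$$
Their initial forms define the six lines through $w(\beta)$. So the
exceptional divisor of the blow-up of $Z_1$ lies in the six-sheeted cover of
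$Z_1$ formed by these lines. This gives a canonical map
$\cS_0\ra\cH^1(\pi_1^!\Ql)$.

Suppose first that $x$ has no other base point. Since $H^1(N_s(b_1))=0$, the
differential of $(L,x)\mapsto f(x)$ has image $\Gamma(L^3\otimes I(-2b_1))$.
Hence $U$ is cut out by $f_0$ and $f_1$ in a smooth variety of dimension $n+2$
on which $f_2=0$. The subvariety $Z_1$ is locally $V_{d-1}\times B^\circ$, so
it is smooth of dimension $n-1$. Its normal space in the smooth variety is
thus the hyperplane $f(z,w,w)=0$. There the conic and the cubic meet
transversally. So the blow-up of $U$ along $Z_1$ is smooth and finite over
$U$, and its exceptional divisor is the whole six-sheeted cover. The assertion
follows from purity.

In general, apply Proposition~\ref{prop:smooth}. Up to smooth morphisms, $U$
is a product in which each $b_i$ contributes a factor $Y_{b_i}$. The condition
of having a base point near $b_i$ involves only that factor: it says that
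$\xi$ vanishes at a point of $G$. The same factor occurs for the quasi-section
with primitive part $s$ and base divisor $b_i$, which we have just treated.
The K\"unneth formula now shows that the cup product of the $r$ local
cohomology complexes is an isomorphism. It also shows that each is lisse, with
cohomology as stated for the permutation system of its six branches. The map
from branches to lines is bijective at points of $Z_1$ with a single base
point. These are dense near $(x,b_i)$, so it is bijective everywhere.
\end{proof}

\begin{lemm}\label{lemm:conf}
Let $\cH_1,\ldots,\cH_r$ be local systems on a smooth connected curve $C$, of
which $r'$ have no non-zero global sections. Then
$H^a(\Conf_r(C),\boxtimes\cH_i)=0$ for $a<r'/2$.
\end{lemm}
\begin{proof}
Remove the diagonals from $C^r$ one at a time. The Gysin sequences express our
cohomology as an iterated extension of the cohomologies of partial diagonals,
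where a diagonal of codimension $c$ is shifted up by $c$. Such a diagonal
involves at most $2c$ indices. By the K\"unneth formula its cohomology starts
in degree at least $r'-2c$. Its contribution thus starts in degree at least
$\max(c,r'-c)\ge r'/2$.
\end{proof}

\begin{prop}\label{prop:tail}
We have $H^a(R_m)=0$ for $a<m/2-O(1)$.
\end{prop}
\begin{proof}
We stratify $Z_m$. It suffices to show that, on each stratum, the
$!$-restriction of $\pi_m^!\Ql$ has no cohomology below degree $3m/2-O(1)$.

By Proposition~\ref{prop:general}, the locus with given $\mu$ on which $s$ is
not general has dimension at most $n-\mu-\eta(d-\mu)+O(1)$. As
$m\le\mu\le\delta d$, facts (a) and (b) give what we need there.

By symmetry, it remains to treat the locus where $s$ is general, the points
$b_1,\ldots,b_r$ are regular, and $b_{r+1},\ldots,b_m$ are not. Let $Z'$ be
its quotient by $\bG_m$; a vanishing range on $Z'$ implies the same range on
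the torsor. Let $x'\in V_{d-r}$ be obtained by dividing $x$ by the first $r$
base points, and consider
$$\rho:Z'\ra Y',\qquad([x],b_1,\ldots,b_m)\mapsto y=([x'],b_{r+1},\ldots,b_m).$$
After subdividing, $Y'$ is a variety and $Z'$ is open in $Y'\times B^r$. The
fiber over $y$ is $\Conf_r(C_y)$, where $C_y$ is $s^{-1}(\cX^{\reg})$ minus
the base points of $x'$.

A base point of multiplicity $e$ lowers the dimension of the space of possible
$s$ by $2e$. Its position restores at most one dimension, and restores none if
it is simple and not regular. Hence
$$\dim Y'\le n-1-2r-2(m-r).$$

The quotient $Z_r/\bG_m$ is open in $\bP(V_{d-r})\times B^r$. By
Lemma~\ref{lemm:six}, our complex on $Z'$ is therefore $\rho^*\cK\otimes\cH$.
Here $\cH$ is the lisse complex of that lemma, and $\cK$ is the $!$-pullback
of $\Ql$ under $Y'\ra\bP(V_{d-r})$. By (a), $\cK\in\pD^{\ge n-1-2r}$.

On a fiber of $\rho$, the cohomology sheaves of $\cH$ are sums of external
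products with $r'$ factors $s^*\cS_0$ and $r-r'$ factors $s^*\cS(-1)$, placed
in degree $2r-r'$. As $s$ is general, Lemma~\ref{lemm:conf} shows that
$R\Gamma(\rho^{-1}(y),\cH)$ starts in degree at least $3r/2$. Since $\rho$ is
smooth, base change gives
$$i_y^!\rho_*(\rho^*\cK\otimes\cH)=i_y^!\cK\otimes R\Gamma(\rho^{-1}(y),\cH)$$
at every closed point $y$. Membership in $\pD^{\ge a}$ is detected on these
costalks, so $\rho_*(\rho^*\cK\otimes\cH)\in\pD^{\ge n-1-2r+3r/2}$. By (b),
its cohomology starts in degree at least $2(m-r)+3r/2\ge3m/2$.
\end{proof}

\subsection*{Few base points}
Let $\cV_m\ra\Omega\times\Conf_m(B^\circ)$ be the product of the affine cones
$\{f=0\}\subset(L\otimes\cE)_{b_i}$, with zero section $o$. Define
$$P_m=R\Gamma(\Omega\times\Conf_m(B^\circ),o^!\Ql)^{\sgn}(m)[3m].$$
Under the evaluation map $U\times\Conf_m(B^\circ)\ra\cV_m$, the preimage of
$o$ is $Z_m$. The complex $\pi_m^!\Ql$ is the local cohomology of
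$U\times\Conf_m(B^\circ)$ along $Z_m$, twisted by $(m)[2m]$. So pullback gives
a map $P_m\ra R_m$.

\begin{prop}\label{prop:head}
The map $P_m\ra R_m$ is an isomorphism on cohomology in degrees up to
$\delta d-3m-O(1)$.
\end{prop}
\begin{proof}
Local cohomology along $o$ is the total fiber of the cube formed by the
cohomologies of the open sets where the vectors indexed by
$J\subset\{1,\ldots,m\}$ are non-zero. The same holds for $Z_m$. Forming a
total fiber does not lower degrees. It is therefore enough to compare these
open sets, for each $J$, in degrees up to $\delta d-O(1)$.

By (c) we may drop the cones not indexed by $J$. We are left with a morphism
of families over $\Conf_m(B^\circ)$ whose fibers are
$$U\cap U_E\ra\Omega_E,\qquad E=\Sigma\cup\{b_i:i\in J\}.$$
The source is open in a product and the target is smooth over the base. For
both families, the costalk of the direct image at a closed point is therefore
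the cohomology of the fiber, twisted by $(-m)[-2m]$. By
Proposition~\ref{prop:stable}, \eqref{eqn:bad}, and (b), the cone of the map
of direct images has all these costalks in degrees at least
$2m+\delta d-O(1)$. The base has dimension $m$, so by Verdier duality the cone
itself lies in degrees at least $\delta d-O(1)$.
\end{proof}

The punctured cone over a smooth cubic threefold $\cX_b$ has reduced
cohomology $H^3(\cX_b)$, $H^3(\cX_b)(-1)$, and $\Ql(-4)$, in degrees $3$, $4$,
and $7$. So the cohomology sheaves of $o^!\Ql(m)[3m]$ form the $m$th external
power of a graded local system $\cG$ of rank $21$ on $B^\circ$, where
\begin{equation}\label{eqn:link}
\cG^1=R^3\pi_*\Ql(1),\qquad\cG^2=R^3\pi_*\Ql,\qquad\cG^5=\Ql(-3).
\end{equation}
In particular $H^a(P_m)=0$ for $a<m$. Use Proposition~\ref{prop:head} for
$m\le\delta d/4$, and Proposition~\ref{prop:tail} for larger $m$. We obtain:

\begin{coro}\label{coro:cohomology}
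For all $m$, and all $a\le\delta d/8-O(1)$, we have
$H^a(R_m)\simeq H^a(P_m)$.
\end{coro}

\begin{rema}
Each component of $M$ has dimension at least $n$. By
Proposition~\ref{prop:dim}, $M$ is smooth of dimension $n$ outside a closed
set of codimension at least $\eta d-O(1)$. The corollary gives
$H^0(M)=H^0(\Omega)$. So for large $d$, the irreducible components of
$\Sect(\cX^\circ/B,d)$ correspond bijectively to those of
$\prod_{b\in\Sigma}\cX^\circ_b$.
\end{rema}

\section{Arithmetic applications}
\label{sect:AA}

We now assume that $\Sigma$, $\cX^\circ$, and $\cL$ are defined over
$k=\bF_q$. Such an $\cL$ exists because $B$ has a divisor of degree one.
Cohomology is still taken over $\bar k$. The filtration and the maps of
Section~\ref{sect:sieve} commute with the geometric Frobenius $\Fr$. For a
place $v$ with residue field $k_v$ of size $q_v$, put
$$\sigma_v=(1-q_v^{-1})\,\frac{\#\cX^\circ_v(k_v)}{q_v^3}.$$
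For $v\in B^\circ$ we have $\sigma_v=1+O(q_v^{-3/2})$.

\subsection*{Betti numbers and traces}

\begin{prop}\label{prop:P}
The group $H^a(P_m)$ has weights at least $a$. The total dimension of
$H^*(P_m)$ is $O(22^m)$. Moreover,
$$\sum_a(-1)^a\operatorname{tr}(\Fr^{-1}|H^a(P_m))
=\frac{\#\Pic^0(B)(k)}{q^g}\prod_{v\in\Sigma}\sigma_v\cdot
\sum_D\prod_{v\in D}(\sigma_v-1),$$
where $D$ runs over the reduced effective divisors of degree $m$ on $B^\circ$.
\end{prop}
\begin{proof}
The sheaves \eqref{eqn:link} have weights $1$, $3$, and $6$, and the base is
smooth. The first assertion follows from \cite{De2}.

For the second, use the Leray spectral sequence of
$\Conf_m(B^\circ)\subset(B^\circ)^m$, as in \cite{To}. Its terms are indexed
by partitions of $\{1,\ldots,m\}$. A block of size $i$ contributes
$H^*(B^\circ,\cG^{\otimes i})$, tensored with the top cohomology of
$\Conf_i(\bA^1)$. The latter restricts to the regular representation of
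$S_{i-1}$. So the sheaf giving the sign-isotypic part for this block has rank
at most $21^i$. Its ramification slopes are bounded by those of $\cG$, so its
cohomology has dimension at most $c\,21^i$ by the
Grothendieck--Ogg--Shafarevich formula. The sign-isotypic part of the whole
page is a sum of products of graded symmetric or exterior powers of these
spaces. Its dimension is at most the coefficient of $T^m$ in
$\prod_i(1-T^i)^{-c\,21^i}$. This product converges for $|T|<1/21$.

Finally, for a lisse sheaf on a smooth variety $Y$, the alternating trace of
$\Fr^{-1}$ on cohomology equals $q^{-\dim Y}$ times the sum of the local
traces of $\Fr^{-1}$. The factor $\Omega$ gives the first factor in our
formula. The twist $(m)$ cancels $q^{-m}$. The local cohomology of the cone at
$v$ has alternating trace $1-\sigma_v$. The sign character and the shift
$[3m]$ together contribute $-1$ for each $v\in D$.
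\end{proof}

Exponential bounds for the Betti numbers of spaces of curves are used in
\cite{DLTT,Ta}. We need the base of the exponential to be absolute. Our input
is a theorem of Wan and Zhang \cite{WZ}: a closed subset of $\bA^N$ defined by
equations of degree at most $e$ satisfies $\dim H_c^*<3(24e+12)^N$.

\begin{prop}\label{prop:betti}
We have $\dim H^*_c(M)=O(108^{6d})$.
\end{prop}
\begin{proof}
Let $Q_e$ be the quotient of $U_\Sigma\subset V_e$ by $\bG_m$. The resolution
\eqref{eqn:cech} exists on all of $Q_d$, and gives
$$\dim H_c^*(M)\le2\sum_{m\le d+O(1)}\dim H_c^*(Q_{d-m})\cdot
\dim H_c^*((B^\circ)^m)^{\sgn}.$$
The last factor grows polynomially in $m$. So it suffices to prove
$\dim H^*_c(Q_e)\le108^{5e+O(\sqrt e)}$ for large $e$.

Fix $c\in B(\bar k)$ and put $L_0=\cO((e+2g)c)$. The map $B^{2g}\ra\Pic^e(B)$
sending $(b_i)$ to $L_0(-\sum b_i)$ is a finite quotient followed by a
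projective bundle. So $H_c^*(Q_e)$ injects into $H_c^*(Q')$, where $Q'$ is the
base change of $Q_e$. A point of $Q'$ consists of $(b_i)$ and a vector
$x\in\Gamma(L_0\otimes\cE)$, up to scalars. We require that $f(x)=0$, that $x$
vanish on $\sum b_i$, and that its first remaining coefficients at $\Sigma$
represent points of $\cX^\circ$.

Stratify $B^{2g}$ by the coincidences among the $b_i$ and $\Sigma\cup\{c\}$.
Subdivide further so that local coordinates and trivializations exist, and
scale one of the coefficients at $\Sigma$ to be $1$. The $b_i$ and these
coefficients then range over finitely many affine varieties. These are
independent of $e$, and we may embed them as intersections of quadrics.

Fix a non-constant function $t$ whose only pole is $c$. The space
$\Gamma(L_0\otimes\cE)$ has dimension $5e+O(1)$. It has a basis of elements
$t^a\epsilon$, with $\epsilon$ in a fixed finite set and $0\le a\le e+O(1)$.
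The equations $f(x)=0$ are cubic. Introduce $O(\sqrt e)$ new variables for the
powers $t(b_i)^{a}$ and $t(b_i)^{a\lceil\sqrt e\rceil}$, where
$a\le\sqrt e+O(1)$ and $b_i\ne c$. They are defined by quadratic equations.
Every power of $t(b_i)$ that occurs in the Taylor coefficients of $x$ is a
product of two of them. The vanishing on $\sum b_i$ thus becomes a system of
degree at most four. Now apply the bound of Wan and Zhang with
$N=5e+O(\sqrt e)$.
\end{proof}

\subsection*{Counting sections}

\begin{theo}\label{theo:main}
Let $k=\bF_q$ have characteristic $p>3$, with $q\ge q_0:=10^{10^6}$. Let
$\pi:\cX\ra B$ be a cubic threefold fibration over $k$. Assume that
\begin{itemize}
\item the generic fiber contains no line defined over $\bar k(B)$;
\item $\cX^\circ$ is an open subset of the smooth locus of $\pi$ that contains
all but finitely many fibers.
\end{itemize}
Then, with $h=2d+\deg\cE-\deg I$,
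$$\#\Sect(\cX^\circ/B,d)(k)=
\frac{q^{4(1-g)}\,\#\Pic^0(B)(k)}{q-1}\prod_v\sigma_v\cdot q^h
+O(q^{h-d/10^5}).$$
\end{theo}
\begin{proof}
Put $w=\lfloor\delta d/9\rfloor$. For a complex $P$ of Frobenius modules, let
$\chi_w(P)$ be the alternating trace of $\Fr^{-1}$ on the part of weight at
most $w$ in $\bigoplus_{a\le w}H^a(P)$.

The trace formula gives
$$q^{-n}\#M(k)=\sum_{a\ge0}(-1)^a\operatorname{tr}(\Fr|H_c^{2n-a}(M)(n)).$$
By \cite{De2}, the eigenvalues in the $a$th term have absolute value at most
$q^{-a/2}$. The singular locus of $M$ has codimension at least $\eta d-O(1)$.
By (b) and Poincar\'e duality on the smooth locus, $H^{2n-a}_c(M)(n)$ is dual
to $H^a(M)$ for $a\le w$. Proposition~\ref{prop:betti} now gives
$$q^{-n}\#M(k)=\chi_w(R\Gamma(M))+O(108^{6d}q^{-w/2}).$$

Corollary~\ref{coro:cohomology} applies in all degrees up to $w+1$. In
particular $H^{w+1}(R_m)$ has no part of weight at most $w$. So in the
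spectral sequence of our filtration, no differential on that part goes from
degree $w$ to degree $w+1$. Hence
$$\chi_w(R\Gamma(M))=\sum_{m\le w}\chi_w(P_m).$$
By Proposition~\ref{prop:P}, this differs from the sum of the full alternating
traces of $\Fr^{-1}$ on all the $P_m$ by
$$O\Big(\sum_{m\le w}22^mq^{-w/2}+\sum_{m>w}22^mq^{-m/2}\Big)
=O(22^wq^{-w/2}).$$
The same proposition evaluates that sum as
$q^{-g}\,\#\Pic^0(B)(k)\prod_v\sigma_v$.

We have $w/2=d/36000+O(1)$ and $108^6\le q^{1/72000}$. So both errors are
$O(q^{-d/10^5})$. To conclude, note that $n-g=h+4(1-g)$, and that each section
over $k$ has $q-1$ lifts to $M(k)$.
\end{proof}

\subsection*{Equidistribution and weak approximation}
Let $X\subset\bP^4_F$ be a smooth cubic, and let $\cX$ be its closure in
$\bP^4\times B$. The Tamagawa measure $\tau_v$ on $X(F_v)$ has the following
description. Suppose the gradient of $f$ has order $e$ at a primitive solution
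$x_v$. For $\nu>e$, the ball of points congruent to $x_v$ modulo $t^\nu$ has
measure $q_v^{e-3\nu}$.

\begin{coro}
Assume that $p>3$, that $q\ge q_0$, and that $X$ satisfies \eqref{L}. Let
$W_v\subset X(F_v)$ be open and closed subsets, equal to $X(F_v)$ for almost
all $v$. The number of points of $X(F)$ of degree $d$ that lie in every $W_v$
is
$$\frac{q^{4(1-g)}\,\#\Pic^0(B)(k)}{q-1}
\prod_v\big((1-q_v^{-1})\,\tau_v(W_v)\big)\cdot q^h+O(q^{h-d/10^5}).$$
In particular, $X$ satisfies the Hasse principle and weak approximation.
\end{coro}
\begin{proof}
Enlarge $\Sigma$ so that $W_v=X(F_v)$ outside it. By additivity we may assume,
for $v\in\Sigma$, that $W_v$ is a ball as above. Extend $x_v$ to a basis
$x_v,y_1,\ldots,y_4$ of $\cO_v^5$. Replace the lattice at $v$ by the span of
$x_v,t^\nu y_1,\ldots,t^\nu y_4$, and divide $f$ by $t^{\nu+e}$.

The new fiber has equation $z_0^2\,l(z_1,\ldots,z_4)=0$, with $l$ linear and
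non-zero. Take $\cX_v^\circ=\{z_0\neq0\}\simeq\bA^3$. The sections of
$\cX^\circ$ are then exactly the points to be counted, with the same degrees.
We have $\sigma_v=1-q_v^{-1}$, and the modification multiplies $q^h$ by
$q_v^{e-3\nu}=\tau_v(W_v)$. So the formula follows from
Theorem~\ref{theo:main}. The product converges absolutely, and is positive
when all $W_v$ are non-empty.
\end{proof}

\begin{rema}\label{rema:lines}
Condition \eqref{L} holds if, at one place,
$$f\equiv c(x_0,x_1,x_2)+tx_3^3+t^2x_4^3\pmod{t^3},$$
where $c$ defines a smooth plane cubic over $k_v$. Indeed, every primitive
solution over $\bar k[[t]]$ has $(x_0,x_1,x_2)\not\equiv0\pmod t$. The
reduction of a line would thus avoid the vertex of the cone $c=0$. It would
then project onto a line in a smooth plane cubic, which is impossible.
\end{rema}

\begin{rema}
We do not treat small $q$, threefolds containing lines, or cubic surfaces.
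Lines invalidate Proposition~\ref{prop:dim}. For cubic surfaces, imposing a
base point does not lower the dimension, so both \eqref{eqn:bad} and the proof
of Proposition~\ref{prop:tail} fail.
\end{rema}

\begin{thebibliography}{DLTT}

\bibitem[AK]{AK} A.~Altman and S.~Kleiman, \emph{Foundations of the theory of
Fano schemes}, Compositio Math. \textbf{34} (1977), 3--47.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux
pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BM]{BM} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math.
J. \textbf{170} (2021).

\bibitem[BNS]{BNS} A.~Bouthier, B.~C.~Ng\^o, and Y.~Sakellaridis, \emph{On the
formal arc space of a reductive monoid}, Amer. J. Math. \textbf{138} (2016).

\bibitem[BGW]{BGW} T.~Browning, J.~Glas, and V.~Y.~Wang, \emph{Optimal sums of
three cubes in $\bF_q[t]$}, preprint, 2024.

\bibitem[BV]{BV} T.~Browning and P.~Vishe, \emph{Rational points on cubic
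hypersurfaces over $\bF_q(t)$}, Geom. Funct. Anal. \textbf{25} (2015),
671--732.

\bibitem[DLTT]{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto, and P.~Tosteson,
\emph{Homological stability and Manin's conjecture for rational curves on
quartic del Pezzo surfaces}, with an appendix by W.~Sawin and M.~Shusterman,
preprint, 2025.

\bibitem[De1]{De1} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie
$\ell$-adique}, SGA $4\frac12$, Lecture Notes in Math. \textbf{569}, 1977.

\bibitem[De2]{De2} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math.
IH\'ES \textbf{52} (1980).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc
theorem}, arXiv:math/0203263.

\bibitem[EV]{EV} J.~Ellenberg and A.~Venkatesh, \emph{Counting extensions of
function fields with bounded discriminant and specified Galois group}, Progr.
Math. \textbf{235}, 2005.

\bibitem[FMT]{FMT} J.~Franke, Yu.~Manin, and Yu.~Tschinkel, \emph{Rational
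points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989),
421--435.

\bibitem[Ga]{Ga} D.~Gaitsgory, \emph{Contractibility of the space of rational
maps}, Invent. Math. \textbf{191} (2013).

\bibitem[GH]{GH} J.~Glas and L.~Hochfilzer, \emph{On a question of Davenport
and diagonal cubic forms over $\bF_q(t)$}, arXiv:2208.05422.

\bibitem[GK]{GK} M.~Grinberg and D.~Kazhdan, \emph{Versal deformations of
formal arcs}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[HT]{HT} B.~Hassett and Yu.~Tschinkel, \emph{Spaces of sections of
quadric surface fibrations over curves}, Compact moduli spaces and vector
bundles, Contemp. Math. \textbf{564}, 2012.

\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{The density of rational points on
cubic surfaces}, Acta Arith. \textbf{79} (1997).

\bibitem[LRT]{LRT} B.~Lehmann, E.~Riedl, and S.~Tanimoto, \emph{Non-free
sections of Fano fibrations}, preprint, 2023.

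\bibitem[Pe]{Pe} E.~Peyre, \emph{Points de hauteur born\'ee sur les
vari\'et\'es de drapeaux en caract\'eristique finie}, Acta Arith.
\textbf{152} (2012).

\bibitem[Ta]{Ta} S.~Tanimoto, \emph{On Manin's conjecture for quartic del
Pezzo fibrations}, arXiv:2608.28471.

\bibitem[Ti]{Ti} Z.~Tian, \emph{Hasse principle for three classes of varieties
over global function fields}, Duke Math. J. \textbf{166} (2017).

\bibitem[To]{To} B.~Totaro, \emph{Configuration spaces of algebraic
varieties}, Topology \textbf{35} (1996).

\bibitem[Ve]{Ve} J.-L.~Verdier, \emph{Sp\'ecialisation de faisceaux et
monodromie mod\'er\'ee}, Ast\'erisque \textbf{101--102} (1983).

\bibitem[WZ]{WZ} D.~Wan and D.~Zhang, \emph{Betti number bounds for varieties
and exponential sums}, arXiv:2501.12623.

\end{thebibliography}

\end{document}
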